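\documentclass[fleqn,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathcal N}
\newcommand{\E}{\mathcal E}
\newcommand{\WW}{\mathbb W}
\newcommand{\pp}{\mathbf p}
\newcommand{\qq}{\mathbf q}
\newcommand{\step}[1]{\medskip\noindent{\sl #1}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Uniqueness and symmetry of the Saturn ring around a spherical particle in an external field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Landau-de Gennes energy of a nematic liquid crystal outside a spherical particle with radial anchoring, in an external field whose coherence length lies well between the nematic coherence length and the particle radius. We prove that above the critical field strength the energy has exactly one minimizer. No symmetry is assumed. The minimizer is axially and mirror symmetric, and its defect set is a single round circle in the equatorial plane, whose distance to the particle we determine. The threshold is sharp: below it, uniqueness and mirror symmetry both fail.
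\end{abstract}

\section{Introduction}

This paper concerns the ground state of a nematic liquid crystal around one spherical particle, in the model with an applied field considered by Alama, Bronsard and Lamy \cite{ABL}. A particle which anchors the molecules along its normal must be accompanied by a defect. This is either a point defect near a pole (the \emph{dipole}) or a disclination loop around the equator (the \emph{Saturn ring}). Experiments \cite{LP} and simulations \cite{Stark,FSYY} show that a strong field favors the ring. The ring is always pictured as one round circle inside an axially and mirror symmetric texture. Our purpose is to prove that this picture is exact.

In nondimensional form the liquid crystal fills $\Omega=\{|x|>1\}\subset\R^3$ and is described by a map $Q$ into the space $\mathcal S_0$ of traceless symmetric $3\times3$ matrices. Its energy is
\begin{gather*}
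E(Q)=\int_\Omega \frac12|\nabla Q|^2+\frac1{\xi^2}f(Q)+\frac1{\eta^2}g(Q),\\
f(Q)=-\frac12|Q|^2-\tr Q^3+\frac34|Q|^4+\frac29,\qquad g(Q)=\sqrt{\frac23}-\frac{Q_{33}}{|Q|},\quad g(0)=0,
\end{gather*}
where $\xi$ and $\eta$ are the nematic and field coherence lengths. The potential $f\ge0$ vanishes on $\N=\{n\otimes n-\frac13I:n\in\mathbb S^2\}$, and $f+g$ vanishes only at $Q_\infty=\mathbf e_3\otimes\mathbf e_3-\frac13I$. We minimize $E$ in
\[
\mathcal H=\{Q\in Q_\infty+H^1(\Omega;\mathcal S_0):\ Q(x)=x\otimes x-\tfrac13I\text{ on }\partial\Omega\}.
\]
The \emph{defect set} of $Q$ is the set where its largest eigenvalue is not simple. Elsewhere the \emph{director} $\pm n$ is the corresponding unit eigenvector.

For $\eta|\ln\xi|\to0$, the leading term of the minimal energy is computed in \cite{ABL}, and shown to be shared equally between the half-spaces $\{\pm x_3>0\}$. Alouges, Chambolle and Stantejsky identified the variational limit of $\eta E$ when $\eta|\ln\xi|\to\beta\in(0,\infty)$, first among axially symmetric maps \cite{ACS1} and then without symmetry \cite{ACS2}. In that limit the ring costs $2\pi\kappa+\pi^2\beta$ and the dipole costs $4\pi\kappa$, where $\kappa=\sqrt[4]{24}$. The two values cross at
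\[
\beta_c=\frac{2\kappa}\pi.
\]
These results concern the order $1/\eta$ of the energy, and do not decide whether an actual minimizer has any symmetry. Axial symmetry is put forward in \cite[\S~2]{ACS1} as expected but open. Rings have been described more precisely in the small particle limit \cite{ABL16}, or when both symmetries are imposed \cite{ABGL,HY}. The closest unconditional symmetry result we know is a computer-assisted theorem for the Dirichlet energy of unit tensors in a ball \cite{DSZ}.

Our main result settles the question in the Saturn ring phase, for $\xi\ll\eta$.

\begin{theorem}\label{t:sym}
For every $\beta<\beta_c$ there exists $\delta>0$ such that, if
\[
\eta\le\delta,\qquad \xi\le\delta\eta,\qquad \eta|\ln\xi|\le\beta,
\]
then $E$ has exactly one minimizer $Q$ in $\mathcal H$. It is smooth and satisfies
\[
Q(Rx)=R\,Q(x)\,{}^tR\qquad\text{for all }R\in O(3)\text{ with }R\mathbf e_3=\pm\mathbf e_3.
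\]
Its defect set is a single circle, centered at the origin and contained in $\{x_3=0\}$. Away from this circle the director lies in the meridian planes.
\end{theorem}

To describe the minimizer we set $\ell=2\eta/\kappa$ and $\e=\xi/\ell$. A point $r(\cos\alpha,0,\sin\alpha)$ of the meridian half-plane is given the conformal coordinates
\[
x=(t,y)\in\Sigma=\{t>0,\ |\ell y|<\pi/2\},\qquad r=e^{\ell t},\quad\alpha=\ell y,\quad\rho=r\cos\alpha.
\]
Let $R_\varphi$ be the rotation of angle $\varphi$ about $\mathbf e_3$, and $JP=\frac{d}{d\varphi}R_\varphi P\,{}^tR_\varphi|_{\varphi=0}$. Writing $Q(R_\varphi x)=R_\varphi P_\varphi(x)\,{}^tR_\varphi$ we have
\begin{equation}\label{eq:slices}
E(Q)=\int_0^{2\pi}\!\!\int_\Sigma\rho\Big[e(P_\varphi)+\frac{\ell^2|\partial_\varphi P_\varphi+JP_\varphi|^2}{2\cos^2\alpha}\Big]dx\,d\varphi,\quad e(P)=\frac12|\nabla P|^2+r^2W(P).
\end{equation}
Here $W=\e^{-2}f+G$, and $G=\sqrt{2/3}\,g$ equals $1-n_3^2$ on $\N$. We denote by $\pp(N)\in\N$ the tensor with director $(\cos N,0,\sin N)$, so that the boundary condition reads $P(0,y)=\pp(\alpha)$. The energy of the boundary layer is
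\begin{gather*}
\mathcal D=\frac1\ell\int_{-\pi/2}^{\pi/2}D(\alpha)\cos\alpha\,d\alpha,\qquad D(\alpha)=\min_{q(0)=\pp(\alpha)}F(q),\\
F(q)=\int_0^\infty r\Big[\frac12|q'|^2+r^2W(q)\Big]dt.
\end{gather*}

Near the equator the minimizer is governed by a problem in the half-plane $H=\{t>0\}$. For $d>0$, let $m_d$ be the least nonnegative solution in $H^+=H\cap\{y>0\}$ of
\begin{equation}\label{eq:md}
-\Delta m=\sin m\cos m,\qquad m(0,y)=0,\qquad m(t,0)=\tfrac\pi2\mathbf 1_{t>d}.
\end{equation}
We set $N_d=\sgn(y)\,m_d(t,|y|)$ and $P_d=\pp(N_d)$. Polar coordinates about a point $a$ are always taken as $x-a=s(-\cos\theta,\sin\theta)$. About $a=(d,0)$ the function $N_d-\theta/2$ is $C^1$, so $P_d$ has a defect of degree $-\frac12$ there. The number
\[
b(d)=\partial_y(N_d-\theta/2)(d,0)
\]
increases strictly with $d$ (Lemma~\ref{l:md}). Finally, for $u=u_1+iu_2$ we let
\[
\qq(u)=\frac12\begin{pmatrix}1+u_1&0&u_2\\0&0&0\\u_2&0&1-u_1\end{pmatrix}-\frac13I,
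\]
and we call $u_0=w_0(s)e^{i\theta}$ the radial vortex solution of $\Delta u=\frac32(|u|^2-1)u$ in $\R^2$.

\begin{theorem}\label{t:asympt}
Assume that
\begin{equation}\label{eq:regime}
\ell\to0,\qquad\e\to0,\qquad\ell|\ln\e|\to\tau\in[0,4/\pi),
\end{equation}
and let $P$ be the meridian profile of the minimizer. There is a unique $d>0$ such that $b(d)=-\tau/4$, and the ring has radius $1+\ell d+o(\ell)$. Moreover $P\to P_d$ in $C^1_{loc}(\overline H\setminus\{(d,0)\})$, the blow-up limits of $P$ at scale $\e$ about its defect are rotated copies of $\qq(u_0)$, and
\[
\frac1{2\pi}\min_{\mathcal H}E=\mathcal D+\frac\pi2|\ln\e|+\gamma+\WW(P_d)+\frac\pi2\tau d+o(1).
\]
The renormalized energy $\WW$ and the constant $\gamma$ are defined in \eqref{eq:WW} and \eqref{eq:gamma}.
\end{theorem}

The condition $\tau<4/\pi$ is the same as $\lim\eta|\ln\xi|<\beta_c$. It cannot be improved.

\begin{proposition}\label{p:sharp}
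Let $\beta>\beta_c$. If $\eta$ is small enough and $\eta\ln(1/\xi)\ge\beta$, then no minimizer is symmetric with respect to $\{x_3=0\}$. In particular the minimizer is not unique.
\end{proposition}

We do not treat moderate values of $\eta/\xi$, nor the axial symmetry of the dipole. The coefficients of $f$ are those of \cite{ABL}. They enter through the identity $f=\frac32|M^2-M|^2$ for $M=Q+\frac13I$, a form of the potential used in \cite{GM}.

The proof of Theorem~\ref{t:sym} starts by replacing the angular term in \eqref{eq:slices} with its tangent at a symmetric candidate. For $j\in\{0,1\}$ let
\[
\E_j(P)=\int_\Sigma\rho\,[e(P)+\ell^2k_j],\qquad k_j=\frac{|JP|^2-j\,|J(P-P^0)|^2}{2\cos^2\alpha},
\]
among maps with $|P|\le1$ and $P(0,y)=\pp(\alpha)$. Here $\E_0$ is the energy of axially symmetric maps divided by $2\pi$, and $P^0$ is a fixed minimizer of $\E_0$. Since $\partial_\varphi P_\varphi$ has zero mean in $\varphi$, convexity gives
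\begin{equation}\label{eq:dual}
E(Q)\ge\int_0^{2\pi}\E_1(P_\varphi)\,d\varphi\quad\text{if }|Q|\le1,\qquad\text{while}\quad\E_1(P^0)=\E_0(P^0).
\end{equation}
It therefore suffices to show that $P^0$ is the only minimizer of the two-dimensional energy $\E_1$.

There are three difficulties. First, the limit problem in $H$ is a nonconvex problem for maps into $\R P^2$ and contains no small parameter. We solve it by comparing the director with its values at mirror points, which leads to a scalar problem. Second, the defect core has five components. We reduce it to a Ginzburg-Landau vortex by showing that there is one point around which every loop turns the director by at least $\pi$. Third, moving the ring vertically costs very little. We compare two minimizers by weighted estimates and Pohozaev identities, following the strategy of Pacard and Rivi\`ere \cite{PR} for Ginzburg-Landau vortices. The restoring force that we find is at least $4-\pi\tau$, so the method reaches the critical field exactly.

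The paper is arranged as follows. We solve the half-plane problem in \S~\ref{s:half}. The upper bound of \S~\ref{s:up} and the lower bound of \S~\ref{s:low} describe the minimizers of $\E_j$ at every scale. Their uniqueness is proved in \S~\ref{s:uniq}, and the main results follow in \S~\ref{s:proof}.

Until \S~\ref{s:proof} we multiply $G$ by a cut-off function of $|Q|$ which vanishes near $0$ and equals $1$ for $|Q|\ge1/4$. This makes $W$ smooth, and still $W\ge c|Q-Q_\infty|^2$. In \S\S~\ref{s:up}--\ref{s:uniq} we work along a sequence satisfying \eqref{eq:regime} and pass to subsequences freely.

\section{The half-plane problem}\label{s:half}

We call $P\in H^1_{loc}(\overline H\setminus\{a\};\N)$ \emph{admissible}, with defect at $a=(d,0)$, if $P=\pp(0)$ on $\partial H$ and $P$ is noncontractible on small circles about $a$. Its renormalized energy is
\begin{equation}\label{eq:WW}
\WW(P)=\lim_{\sigma\to0,\,L\to\infty}\Big[\int_{\{|y|<L\}\setminus B_\sigma(a)}\big(|\nabla n|^2+1-n_3^2\big)-4L-\frac\pi2\ln\frac1\sigma\Big].
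\end{equation}
The limit exists by monotonicity. Indeed a small circle of radius $\sigma$ carries energy at least $\pi/(2\sigma)$, and a horizontal half-line carries at least $2\int|\partial_tn_3|\ge2$. The value $2$ is attained only by $\pp(\pm m_\infty)$, where $m_\infty(t)=\arctan\sinh t$. Throughout this section $T=\pi/2$.

\begin{proposition}\label{p:half}
If $P$ is admissible with defect at $(d,0)$ and $d'=\min(d,T)$, then $\WW(P)\ge\WW(P_{d'})$. In case of equality we have $d\le T$, $P(t,y)=P_d(t,\pm y)$, and $m_d\ge\pi/4$ for $t\ge T$.
\end{proposition}

\begin{proof}
We assume $\WW(P)<\infty$, and use Lemmas~\ref{l:md} and \ref{l:U} below. The functions $u$, $M$ and $U$ are those of Lemma~\ref{l:U}.

\step{Step 1: reduction to a scalar function.} Let $n^\pm\colon H^+\to\mathbb S^2$ be the liftings \cite{BZ} of $P(t,\pm y)$ which equal $\mathbf e_1$ at $t=0$. The vectors $n^e=\frac12(n^++n^-)$ and $n^o=\frac12(n^+-n^-)$ are orthogonal, and we write
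\[
n^e=\cos m\;\hat n^e,\qquad n^o=\sin m\;\hat n^o,\qquad m\in[0,\pi/2],\quad|\hat n^e|=|\hat n^o|=1.
\]
On $\{y=0\}$ we have $n^+=n^-$ for $t<d$ and $n^+=-n^-$ for $t>d$. Hence $m$ has the boundary values in \eqref{eq:md}. The mean of the energy densities of $n^+$ and $n^-$ is
\begin{equation}\label{eq:mean}
|\nabla m|^2+\cos^2m\,|\nabla\hat n^e|^2+\sin^2m\,|\nabla\hat n^o|^2+1-(n^e_3)^2-(n^o_3)^2.
\end{equation}
By orthogonality, $1-(n^e_3)^2-(n^o_3)^2\ge G_0(m):=\min(\cos^2m,\sin^2m)$. We use this for $t>T$. For $t<T$ we absorb $(n_3^e)^2$ into the gradient. The Cauchy-Schwarz inequality gives
\[
(\partial_t|n^e_3|)_+^2\le(m_t)_-^2+\cos^2m\,|\partial_t\hat n^e|^2.
\]
Also $|n^e_3|\le\int_0^t(\partial_t|n_3^e|)_+$, so Wirtinger's inequality yields $\int_0^T(n_3^e)^2\le\int_0^T(\partial_t|n^e_3|)_+^2$. On almost every horizontal half-line, the integral of \eqref{eq:mean} is therefore at least that of $\tilde e(m)+R_1$, where
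\begin{align*}
\tilde e(m)&=(m_t)_+^2+m_y^2+\mathbf 1_{t<T}\cos^2m+\mathbf 1_{t>T}\,G_0(m),\\
R_1&=\sin^2m\,\big[|\nabla\hat n^o|^2+\mathbf 1_{t<T}(1-(\hat n_3^o)^2)\big].
\end{align*}
Set $\bar m=m_{d'}$, $z=\max(m,U)$, and
\[
R_2=\sin^2\bar m\,\Big|\partial_y\frac{\sin z}{\sin\bar m}\Big|^2+\cos^2\bar m\,\Big|\partial_y\frac{\cos z}{\cos\bar m}\Big|^2.
\]
We are going to prove that
\begin{equation}\label{eq:remainders}
\WW(P)\ge\WW(P_{d'})+2\int_{H^+}(R_1+R_2).
\end{equation}

\step{Step 2: approximation.} The function $m-m_d$ belongs to $H^1(\{0<y<L\})$ for each $L$. Near $a$ this holds because $\nabla(m-\theta/2)$ and $\nabla\theta$ are orthogonal in $L^2$ of each half-annulus. For large $t$ it follows from Poincar\'e's inequality in $y$. Along a sequence $L\to\infty$ the half-lines $y=\pm L$ have energy tending to $2$, so that $m(\cdot,L)-m_\infty\to0$ in $H^1$. We may thus join $m$ to $m_d$ across $\{L<y<L+1\}$ with an error $o(1)$.

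Next we approximate $m-m_d$ in $H^1$ by Lipschitz functions with compact support in $H^+$, keeping $0\le m\le\pi/2$. The renormalized integral of $\tilde e$ is continuous under this approximation, because $m_d$ solves \eqref{eq:md} and $\partial_tm_d\ge0$. The integral of $R_2$ is lower semicontinuous. Finally, the energies of $m_d$ and $\bar m$ in $\{y<\sigma\}$, outside the discs of radius $\sigma$ about their defects, have the same limit as $\sigma\to0$. So it suffices to show, when $m-m_d$ is Lipschitz with compact support in $H^+$, that
\begin{equation}\label{eq:scalar}
\iint\tilde e(m)\ge\iint\big(|\nabla\bar m|^2+\cos^2\bar m+R_2\big)-o(1).
\end{equation}
Here and in the next two steps, double integrals are restricted to $\sigma<y<L$, and $o(1)$ refers to $\sigma\to0$ and $L\to\infty$.

\step{Step 3: replacing $m$ by $z$.} Let $v=\min(m,U)$. Since $\tilde e(m)+\tilde e(U)=\tilde e(z)+\tilde e(v)$, the inequality $\iint\tilde e(m)\ge\iint\tilde e(z)-o(1)$ will follow from
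\begin{equation}\label{eq:below}
\iint\tilde e(v)\ge\iint\tilde e(U)-o(1).
\end{equation}
We use rearrangements in $t$ for fixed $y$. They are order preserving contractions in $L^2(dt)$, so they do not increase $\iint v_y^2$. By the coarea formula, $\int v_t^2\,dt$ for the monotone (resp.\ symmetric) rearrangement is at most the part of the original integral carried by any one (resp.\ two) of the crossings of each level.

First replace $v$ on $(0,T)$ by its increasing rearrangement. This does not increase $\iint\tilde e(v)$, preserves $v\le u$ there, and creates at most a downward jump at $t=T$. Let $\phi=u-v\ge0$ on $(0,T)$, and define
\[
\tilde v=M\ \text{ for }t<0,\qquad\tilde v=(M-\phi)_+\ \text{ for }0<t<T,\qquad\tilde v=v\ \text{ for }t>T.
\]
As $u$ and $M$ take values in $[0,\pi/4]$, we have $\cos^2v-\cos^2u\ge\sin^2\phi$ and
\[
\sin^2\tilde v-\sin^2M+\phi\sin2M=\int_0^\phi\big[\sin2M-\sin\big(2(M-\mu)_+\big)\big]d\mu\le\int_0^\phi\sin2\mu\,d\mu=\sin^2\phi.
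\]
Using $\Delta u=0$ and $2\Delta M=\sin2M$ we deduce, for $0<t<T$,
\[
\tilde e(v)-\tilde e(u)\ge\big(|\nabla\tilde v|^2+\sin^2\tilde v\big)-\big(|\nabla M|^2+\sin^2M\big)+2\dv\big(\phi\nabla(M-u)\big).
\]
The flux of $\phi\nabla(M-u)$ vanishes at $t=0$, and is nonnegative at $t=T$ by Lemma~\ref{l:U}. It is $o(1)$ at $y=L$, and also at $y=\sigma$, where $\phi\le u\to0$. Setting $A(w)=\iint_{t<T}|\nabla w|^2+\sin^2w$, with $t$ ranging over $(-\infty,T)$, we obtain
\[
\iint\tilde e(v)-\iint\tilde e(U)\ge\iint_{t\in\R}\big[(\tilde v_t)_+^2+\tilde v_y^2+G_0(\tilde v)\big]-2A(M)-o(1).
\]
The function $\tilde v(\cdot,y)$ crosses every level in $(0,\pi/2)$ upwards. So the last integral is at least $2A(w)$, where $w$ is the symmetric decreasing rearrangement of $\min(\tilde v,\frac\pi2-\tilde v)$ about $t=T$. By convexity of $\sin^2$ on $[0,\pi/4]$,
\[
A(w)-A(M)\ge2\Big[\int_{-\infty}^T(w-M)M_y\,dt\Big]_{y=\sigma}^{y=L}.
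\]
The term at $y=L$ is $o(1)$. Let $\theta_c$ denote the polar angle about $(c,0)$. On $\{y=\sigma\}$, up to errors $O(\sigma)$ in $L^2(dt)$, we have $m=\theta_d/2$ and $U=M=\theta_T/2$. By the contraction property we then have $\tilde v=\theta_{\max(d,T)}/2$ and $w=M$, up to such errors. Since $\|M_y(\cdot,\sigma)\|_{L^2}\le C\sigma^{-1/2}$, the term at $y=\sigma$ is $O(\sqrt\sigma)$. This proves \eqref{eq:below}.

\step{Step 4: a Picone identity.} Since $z\ge\pi/4$ for $t>T$, the potential in $\tilde e(z)$ is $\cos^2z$ everywhere. Equation \eqref{eq:md} gives
\begin{align*}
|\nabla z|^2+\cos^2z={}&|\nabla\bar m|^2+\cos^2\bar m+\dv\Big(\frac{\sin^2z-\sin^2\bar m}{\sin\bar m\cos\bar m}\nabla\bar m\Big)\\
&+|\cos z\,\nabla z-\sin z\cot\bar m\,\nabla\bar m|^2+|\sin z\,\nabla z-\cos z\tan\bar m\,\nabla\bar m|^2.
\end{align*}
As $\bar m_t\ge0$, the last line is at least $(z_t)_-^2+R_2$. The flux vanishes at $t=0$ and as $t\to\infty$. Harnack's inequality gives $|\bar m_y|\le C\sin\bar m\cos\bar m/\min(y,1)$, so the flux density through a horizontal line is at most
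\[
2|z-\bar m||\bar m_y|+C|z-\bar m|^2/\min(y,1).
\]
The norm $\|z-\bar m\|_{L^2(dt)}$ is $O(\sigma)$ at $y=\sigma$ and $o(1)$ at $y=L$. Both fluxes are therefore $o(1)$, which proves \eqref{eq:scalar} and \eqref{eq:remainders}.

\step{Step 5: the equality case.} If $R_2=0$, then $\sin z/\sin\bar m$ and $\cos z/\cos\bar m$ depend only on $t$. Since $\bar m(t,\cdot)$ is not constant, both equal $1$, and $z=\bar m$. On each side of $\{t=T\}$ the functions $\bar m$ and $U$ are analytic, and they differ for large $y$. Thus $\bar m>U$ almost everywhere, so that $m=\bar m$ and $d=d'$. Next, $R_1=0$ gives $\hat n^o=\pm\mathbf e_3$, hence $n^e_3=0$. Then \eqref{eq:mean} shows that $\nabla\hat n^e=0$, so $\hat n^e=\mathbf e_1$.
\end{proof}

We will often use that, for $t_0\ge0$ and $\psi(0)=0$,
\begin{equation}\label{eq:coerc}
\int_0^\infty\psi'^2+\big(1-2\sech^2(t+t_0)\big)\psi^2\,dt\ge\int_0^\infty\psi^2\,dt.
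\end{equation}
This holds because $\tanh$ is a positive solution of $-\psi''=2\sech^2(t)\,\psi$.

\begin{lemma}\label{l:md}
We have $0<m_d<\pi/2$ and $\partial_tm_d\ge0$ in $H^+$. The function $m_d-m_\infty$ and its gradient decay exponentially at infinity. The function $N_d-\theta/2$ is $C^1$ near $(d,0)$, and $b$ is strictly increasing.
\end{lemma}

\begin{proof}
Monotone iteration from $0$ produces $m_d$, and shows that it lies below every supersolution with values in $[0,\pi/2]$. The function $m_d-\theta/2$ is bounded, has bounded Laplacian and vanishes on $\{y=0\}$, so its odd extension is $C^1$. For $c>0$, both $m_d(t+c,y)$ and $m_{d+c}(t+c,y)$ are supersolutions. The first gives $\partial_tm_d\ge0$. The second gives $b(d+c)>b(d)$ by Hopf's lemma.

Sliding a small compactly supported subsolution shows that $m_d$ is bounded below far from $\partial H^+$. Hence $m_d\to\pi/2$ as $t\to\infty$, uniformly in $y$. Moreover $m_d\to m_\infty$ as $y\to\infty$, because $m_\infty$ is the only solution in $H$ with values in $(0,\pi/2)$ which vanishes on $\partial H$ \cite{BCN}. So $m_d-m_\infty$ solves a linear equation whose potential is asymptotic to $1-2\sech^2t$. Testing it with exponential weights and using \eqref{eq:coerc} gives the decay.
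\end{proof}

\begin{lemma}\label{l:U}
The function $u=\frac12\arctan(\tan t\tanh y)$ is harmonic in $(0,T)\times(0,\infty)$. There is a function $M\colon(-\infty,T)\times(0,\infty)\to(0,\pi/4)$ such that
\[
\Delta M=\sin M\cos M,\qquad M(t,0)=0,\qquad M(T,y)=\pi/4,\qquad M_t(T,y)\ge u_t(T,y).
\]
For $y\le1$, the gradients of $u-\theta_T/2$ and $M-\theta_T/2$ are $O(1/(1+|t|))$. Define $U=u$ for $t<T$, and $U(t,y)=\frac\pi2-M(2T-t,y)$ for $t>T$. As $y\to\infty$, $M_y\to0$ in $L^1(dt)$, and $U$ tends to a function which is smaller than $m_\infty$ for $t>0$.
\end{lemma}

\begin{proof}
We have $2u=-\arg\cos(t+iy)$. Let $\psi=\arctan(\tanh y/\sinh(T-t))$. A direct computation gives
\[
\Delta\psi=\sin\psi\cos\psi\,(\tanh^2y-\sech^2y\,\cos2\psi)\le\sin\psi.
\]
So $\psi/2$ is a supersolution, and there is a solution $M$ with $0\le M\le\psi/2$. On $\{t=T\}$ it satisfies $M_t\ge\psi_t/2=\frac12\coth y=u_t$. The gradient bounds follow by odd reflection across $\{y=0\}$ and $\{t=T\}$, and from $M\le Ce^t$. By comparison $M$ increases with $y$, so it converges to the one-dimensional solution. Thus $U$ tends to $t/2$ on $(0,T)$, and on $(T,\infty)$ to the translate of $m_\infty$ which equals $\pi/4$ at $T$. Finally, $m_\infty$ is concave and $m_\infty(T)>\pi/4$.
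\end{proof}

We also need the nondegeneracy of $P_d$. A \emph{Jacobi field} along an $\N$-valued solution of $\dv[P,\nabla P]=[P,DG(P)]$ is a tangent field which solves the linearized equation. Along $\pp(N)$ we write the variation of the director as $\phi\,(-\sin N,0,\cos N)+v\,\mathbf e_2$. The equations are then
\begin{equation}\label{eq:jacobi}
\Delta\phi+\cos2N\,\phi=0,\qquad\Delta v+(|\nabla N|^2-\sin^2N)\,v=0.
\end{equation}
For $N=N_d$, the component $v$ changes sign across the ray $\{t>d,\,y=0\}$, as the director does. We define the torque and the horizontal force on a circle about $a$ by
\[
\mathcal T_\sigma(P)=\int_{\partial B_\sigma}[P,\partial_sP],\qquad\mathcal F_\sigma(P)=\int_{\partial B_\sigma}P_t\cdot\partial_sP-\Big(\frac12|\nabla P|^2+G(P)\Big)\partial_ts.
\]
If $\psi$ is $C^1$, expanding the integrand gives
\begin{equation}\label{eq:force}
\lim_{\sigma\to0}\mathcal F_\sigma\big(\pp(\theta/2+\psi)\big)=2\pi\,\psi_y(a).
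\end{equation}

\begin{proposition}\label{p:jacobi}
Assume $m_d\ge\pi/4$ for $t\ge T$. Let $V$ be a Jacobi field along $P_d$ which vanishes on $\partial H$ and decays exponentially at infinity. Assume that $\widetilde V=V+h\cdot\nabla P_d$ is $O(s^{-1/2})$ for some $h\in\R^2$, and that the derivatives of $\mathcal T_\sigma$ and $\mathcal F_\sigma$ at $P_d$ in the direction $\widetilde V$ tend to $0$ with $\sigma$. Then $h_1=0$ and $V=-h_2\,\partial_yP_d$.
\end{proposition}

\begin{proof}
Let $\phi,v$ be the components of $\widetilde V$. Near $a$ we have $\Delta\phi=O(s^{-1/2})$ and $\Delta v+v/(4s^2)=O(s^{-3/2})$. Fourier expansion in $\theta$ shows that $\phi-c_0\ln s$ is $C^1$ and that
\[
v=(c_1\ln s+c_3)\cos\tfrac\theta2+(c_2\ln s+c_4)\sin\tfrac\theta2+O(s^{1/2}),
\]
with the corresponding expansion for $\nabla v$. The three components of the torque condition give $c_0=c_1=c_2=0$. By \eqref{eq:force}, the force condition then gives $\phi_y(a)=0$.

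Let $w$ be the even or the odd part of $v$ with respect to $y$. It is bounded, and decays at infinity. With cut-off functions $\zeta\to1$, logarithmic near $a$, we get
\[
\int_{H^+}|\nabla(\zeta w)|^2-(|\nabla m_d|^2-\sin^2m_d)(\zeta w)^2=\int_{H^+}w^2|\nabla\zeta|^2\longrightarrow0.
\]
The operator of this quadratic form maps $\cos m_d$ to $0$ and $\sin m_d$ to itself. On $\{y=0\}$, the even part satisfies the same Dirichlet and Neumann conditions as $\cos m_d$, and the odd part the same as $\sin m_d$. By Picone's inequality, the left side is at least $\int\cos^2m_d\,|\nabla(\zeta w/\cos m_d)|^2$ in the even case, and at least $\int(\zeta w)^2$ in the odd case. Since $w=0$ on $\partial H$, we conclude that $v=0$.

We have $\cos2N_d<1$ for $t<T$, $y\neq0$, and $\cos2N_d\le0$ for $t\ge T$. By Wirtinger's inequality the form $\int|\nabla\psi|^2-\cos2N_d\,\psi^2$ is positive on $H^1_0(H)\setminus\{0\}$. The even part of $\phi$ belongs to $H^1_0(H)$, so it vanishes. We may assume $h_1\ge0$. The function $\phi-h_1\partial_tm_d$ vanishes at $t=0$ and decays at infinity, so $\phi_-\in H^1_0(H^+)$. Testing with $\phi_-$ gives $\phi\ge0$ in $H^+$. Hopf's lemma and $\phi_y(a)=0$ now force $\phi=0$. The boundary values of $\phi$ give $h_1=0$.
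\end{proof}

\section{Upper bound}\label{s:up}

We write $e_\e(P)=\frac12|\nabla P|^2+\e^{-2}f(P)$. For $P=\qq(u)$ this is the Ginzburg-Landau density $e_{GL}(u)=\frac14|\nabla u|^2+\frac3{16\e^2}(1-|u|^2)^2$. By \cite{BBH} there is a constant $\gamma$ such that
\begin{equation}\label{eq:gamma}
\min\Big\{\int_{B_\sigma}e_{GL}(u):u=e^{i\theta}\text{ on }\partial B_\sigma\Big\}=\frac\pi2\ln\frac\sigma\e+\gamma+o(1)\qquad\text{as }\frac\sigma\e\to\infty.
\end{equation}

\begin{proposition}\label{p:up}
For every $d>0$,
\[
\min\E_0\le\mathcal D+\frac\pi2|\ln\e|+\gamma+\WW(P_d)+\frac\pi2\tau d+o(1).
\]
\end{proposition}

\begin{proof}
Fix $\sigma$ small and $L$ large. In the disc $B_\sigma$ about $(d,0)$ we take $\qq(u)$, with $u$ minimizing \eqref{eq:gamma}. There $\rho=1+\ell d+O(\ell\sigma)$, which accounts for the term $\frac\pi2\tau d$. In $B_{2\sigma}\setminus B_\sigma$ we interpolate between the angles $\theta/2$ and $N_d$, and in the rest of $\{|y|<L\}$ we take $P_d$.

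For $y>L+1$ we take the minimizers $q_\alpha$ of Lemma~\ref{l:layer}(c) below, and for $y<-L-1$ their mirror images. They satisfy $\|\partial_yq_\alpha\|\le C\ell$ and $\|Jq_\alpha\|\le C\cos\alpha$, so this region contributes its share of $\mathcal D$ up to $O(\ell)$. For $L<|y|<L+1$ we interpolate the angle and the eigenvalues linearly. By Lemmas~\ref{l:md} and \ref{l:layer}(a), all errors vanish when we let $\ell,\e\to0$ and then $\sigma\to0$, $L\to\infty$.
\end{proof}

Let $L^\pm_\alpha=\pp(N)$, where $N'=\pm\cos N$ and $N(0)=\alpha$, and let $\|q\|^2=\int_0^\infty r|q'|^2+r^3|q|^2$. A path with $q(0)=\pp(\alpha)$ and $F(q)\le5$ stays within $C\sqrt\e$ of $\N$. Its director, lifted so as to start from $(\cos\alpha,0,\sin\alpha)$, tends to $\pm\mathbf e_3$. We call this sign the \emph{type} of $q$.

\begin{lemma}\label{l:layer}
The following hold as $\ell,\e\to0$, uniformly in $\alpha$.
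\begin{itemize}
\item[(a)] $D(\alpha)\to2(1-|\sin\alpha|)$. For each $\delta>0$ there is $\delta'>0$ such that a path of type $\pm$ with $F(q)\le D(\alpha)+\delta'$ satisfies $\|q-L^\pm_\alpha\|^2+\e^{-2}\int r^3f(q)\le\delta$.
\item[(b)] A path of type $-\sgn\alpha$ satisfies $F(q)\ge D(\alpha)+(4-o(1))|\sin\alpha|$.
\item[(c)] For $\alpha\in[0,\pi/2]$ there are minimizers $q_\alpha$, having $\mathbf e_2$ as an eigenvector, such that $\|q_\alpha-q_{\alpha'}\|\le C|\alpha-\alpha'|$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) This is the one-dimensional analysis of \cite{ABL}. A path of type $\pm$ satisfies
\begin{equation}\label{eq:MM}
F(q)\ge(1-o(1))\int_0^\infty|n'|^2+1-n_3^2\ge2(1\mp\sin\alpha)-o(1),
\end{equation}
and $L^\pm_\alpha$ is the only optimal path of the limit problem. Almost minimizers converge weakly to an optimal path. No energy is lost in the limit, so they converge strongly.

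(b) Suppose the claim fails along a sequence with $\alpha>0$. By \eqref{eq:MM}, $\alpha\to0$. By (a), the mirror image of $q$, which starts from $\pp(-\alpha)$, converges to $\pp(m_\infty)$. Rotate it about $\mathbf e_2$ so as to increase its angle by $2\alpha\chi(t)$, where $\chi$ has compact support and $\chi(0)=1$. This leaves $f$ unchanged and gives a competitor for $D(\alpha)$. Its energy is
\[
F(q)+2\alpha\int_0^\infty(2m_\infty'\chi'-\chi\sin2m_\infty)\,dt+o(\alpha)=F(q)-4\alpha+o(\alpha),
\]
a contradiction.

(c) Given a minimizer, keep its eigenvalues, take $\mathbf e_2$ as the eigenvector of the smallest one, and take the director at angle $N=\arcsin|n_3|$. This does not increase $F$. In terms of $N$ and the eigenvalues $\mu$,
\[
F=\int r\Big[\frac12|\mu'|^2+(\mu_1-\mu_2)^2N'^2+r^2\big(\e^{-2}f(\mu)+G(\mu,N)\big)\Big]dt.
\]
Take as unknown the deviation of $(N,\mu)$ from its value for $L^+_\alpha$. Apart from the term $\e^{-2}f$, this functional is uniformly smooth in $\alpha$ and in the unknown, for the norm $\|\cdot\|$. The Hessian of $\e^{-2}f(\mu)$ is at least $c\e^{-2}$ near the vacuum. By \eqref{eq:coerc}, $F$ is thus uniformly convex on a ball of fixed radius. That ball contains the minimizers by (a), so they are Lipschitz in $\alpha$.
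\end{proof}

\section{Lower bound}\label{s:low}

In this section we match the upper bound and deduce the structure of minimizers. A \emph{box} is a set $\{0\le\ell t\le\bar t,\ |\alpha|\le\bar\alpha\}$ with fixed $\bar t$ and fixed $\bar\alpha<\pi/2$.

\begin{proposition}\label{p:low}
Let $P$ minimize $\E_j$ and let $K$ be a box. There exist $d\le\pi/2$ with $b(d)=-\tau/4$ and points $a=(t_a,y_a)$ such that, with $s=|x-a|$:
\begin{itemize}
\item[(i)] $t_a\to d$, $\ell y_a^2\to0$, and $P(\cdot,y_a+\cdot)\to P_d$ in $C^1_{loc}(\overline H\setminus\{(d,0)\})$. Moreover $m_d\ge\pi/4$ for $t\ge\pi/2$, and equality holds in Proposition~\ref{p:up} for this $d$.
\item[(ii)] Near points of $K$ where $s\to\infty$, $P-L_\alpha^\pm\to0$ in $C^1$, with $\pm=\sgn(y-y_a)$.
\item[(iii)] If $\e\ll\sigma\ll1$, then $P(a+\sigma\,\cdot)$ converges in $C^1_{loc}(\R^2\setminus\{0\})$ to a rotated copy of $\pp(\theta/2)$. The maps $P(a+\e\,\cdot)$ converge in $C^1_{loc}(\R^2)$ to a rotated copy of $\qq(u_0)$. The point $a$ is the only defect of $P$ in $K$.
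\item[(iv)] In $K$ we have $|\nabla P|^2+\e^{-2}|Df(P)|\le C+C(\e+s)^{-2}$. For fixed small $\sigma$ we have $\int_{B_\sigma(a)}e(P)=\frac\pi2|\ln\e|+O(1)$.
\end{itemize}
\end{proposition}

We will need the Pohozaev identities of the Lagrangian $\mathcal L=\rho(e+\ell^2k_j)$. For a smooth critical point $P$ and a vector field $X$,
\begin{equation}\label{eq:poh}
\dv\big(\rho\,\partial_XP\cdot\nabla P-\mathcal LX\big)=\rho\sum_{i,l}\partial_iX_l\,\partial_iP\cdot\partial_lP-\mathcal L\dv X-X\cdot(\mathcal L_t,\mathcal L_y),
\end{equation}
where the derivatives of $\mathcal L$ with respect to its explicit dependence on $x$ are
\begin{align*}
\mathcal L_t&=\ell\mathcal L+2\ell\rho r^2W+j\ell^2\rho\sec^2\alpha\;J(P-P^0)\cdot JP^0_t,\\
\mathcal L_y&=-\ell\rho\tan\alpha\,(e-\ell^2k_j)+j\ell^2\rho\sec^2\alpha\;J(P-P^0)\cdot JP^0_y.
\end{align*}

\begin{proof}[Proof of Proposition~\ref{p:low}]
The argument is run first for $j=0$. This case implies Lemma~\ref{l:out} below, according to which $\ell^2\int\rho|k_1|\le C\sqrt\ell$ whenever $|P|\le1$. Then $\E_1$ has minimizers by the direct method, and the same argument applies to them.

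For $j=0$, truncation gives $|P|^2\le2/3$. For $j=1$, inward variations show that $(|P|^2-\frac34)_+$ is a subsolution of $-\Delta-\nabla\ln\rho\cdot\nabla+c\e^{-2}$ in $\{|\alpha|\le\bar\alpha\}$, for any fixed $\bar\alpha<\pi/2$. In both cases the constraint is inactive in such a region. So $P$ is a smooth critical point there, and $|\nabla P|\le C/\e$ in boxes.

Define the excess $\mathcal X=\int X(y)\cos\alpha\,dy$, where
\[
X(y)=F(P(\cdot,y))-D(\alpha)+\frac12\int_0^\infty r|P_y|^2dt\ge0.
\]
Proposition~\ref{p:up} gives
\begin{equation}\label{eq:excess}
\mathcal X\le\frac\pi2|\ln\e|+\gamma+\WW(P_{d'})+\frac\pi2\tau d'+o(1)\qquad\text{for every }d'>0.
\end{equation}

\step{Step 1: locating the defect.} Fix a small $\delta_0>0$. Call the line at height $y$ \emph{tame} if $F(P(\cdot,y))\le D(\alpha)+4|\sin\alpha|+\delta_0$. The tame lines of a given type form a closed set. By Lemma~\ref{l:layer}(b),
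\begin{equation}\label{eq:wrong}
X(y)\ge(4-o(1))|\sin\alpha|\qquad\text{unless the line is tame of type }\sgn y.
\end{equation}
Since $\frac\pi2\tau<2$, we can fix $\bar\alpha<\pi/2$ with $2\sin^2\bar\alpha>\frac\pi2\tau$. By \eqref{eq:excess} and \eqref{eq:wrong}, tame lines of both types occur in $\{|\alpha|\le\bar\alpha\}$. Let $Y$ be minimal such that both occur in $[-Y,Y]$. Then the lower bound in \eqref{eq:wrong} holds on all of $(0,Y)$ or on all of $(-Y,0)$. Pick tame lines $y_1<y_2$ in $[-Y,Y]$, of opposite types, with no tame line between them.

Let $t_1$ be any number such that $P$ is close to $Q_\infty$ on these two lines for $t\ge t_1$, and
\begin{equation}\label{eq:t1}
\int_{y_1}^{y_2}\big(|P_y|^2+W(P)\big)(t_1,y)\,dy\le\delta_0.
\end{equation}
On the boundary of $\mathcal R=[0,t_1]\times[y_1,y_2]$, the map $P$ has bounded tangential energy and a noncontractible director. Extend $P|_{\mathcal R}$ by composing with the nearest point projection onto $\mathcal R$. We apply Lemma~\ref{l:center} below to this extension, in a larger rectangle, and obtain $a\in\mathcal R$ and a map $u$.

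For $\e\le\sigma\le1$, either $u$ has degree one on $\partial B_\sigma(a)$ or it vanishes somewhere on that circle. If $\mu$ is the minimum of $\min(|u|,1)$ on the circle, then as in \cite{Jerrard}
\[
\int_{\partial B_\sigma}\frac{|\partial_\theta u|^2}{4\sigma^2}+\frac{3(1-|u|^2)^2}{32\e^2}\ge\frac{\pi\mu^2}{2\sigma}+\frac{c(1-\mu)^2}\e\ge\frac\pi{2(\sigma+C\e)}.
\]
For the extended map this gives
\begin{equation}\label{eq:circle}
Z(\sigma):=\int_{\partial B_\sigma}e_\e-\frac\pi{2(\sigma+C\e)}\ge\frac12\int_{\partial B_\sigma}|\partial_sP|^2+\e^{-2}f(P).
\end{equation}
The extension has bounded energy in $B_1(a)\setminus\mathcal R$, and $\rho\ge\cos\ell Y$ in $\mathcal R$. Let $\mathcal X_L$ be the part of $\mathcal X$ coming from $\{|y-y_a|>L\}$. Then
\[
\mathcal X\ge\cos(\ell Y)\Big[\frac\pi2|\ln\e|+\int_\e^1Z\Big]+\mathcal X_1+\int_{\{|y-y_a|<1\}\setminus(B_1(a)\cap\mathcal R)}\rho\,e-C.
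\]
On the other hand,
\[
\mathcal X_1\ge(2-o(1))\frac{\sin^2\ell Y}\ell-C,\qquad(1-\cos\ell Y)\frac\pi2|\ln\e|\le\Big(\frac\pi2\tau+o(1)\Big)\frac{\sin^2\ell Y}\ell.
\]
Since $\frac\pi2\tau<2$, comparison with \eqref{eq:excess} bounds $\ell Y^2$, $\int_\e^1Z$, $\mathcal X_1$ and the last integral, independently of $t_1$.

The lines between $y_1$ and $y_2$ have $X\ge\delta_0$, so $y_2-y_1\le C$. Since $\ell Y\to0$, Lemma~\ref{l:layer}(a) applies to the lines $y_1$ and $y_2$. The energy between them is bounded outside a unit disc, so \eqref{eq:t1} can be met with $t_1\le C$. We fix such a $t_1$ and the corresponding $a$ and $u$.

Finally $\dist(a,\partial\mathcal R)\ge c$. Indeed, for $\e+\dist(a,\partial\mathcal R)\ll\sigma\ll1$, almost half of $\partial B_\sigma(a)$ lies outside $\mathcal R$, and on that part the director travels a length $O(\sqrt\sigma)$. Then $Z(\sigma)\ge c/\sigma$ for such $\sigma$, which contradicts $\int Z\le C$ if $\dist(a,\partial\mathcal R)\to0$.

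\step{Step 2: the sharp bound.} By Step 1, $t_a\to d>0$, and $P(\cdot,y_a+\cdot)$ converges weakly in $H^1_{loc}(\overline H\setminus\{(d,0)\})$ to an admissible map $P_*$. Since $\int Z\le C$, there are radii $\sigma_1$ with $\sigma_1Z(\sigma_1)\to0$ and with $\sigma_1/\e\to\infty$ as slowly as we wish. On $\partial B_{\sigma_1}$ the inequalities leading to \eqref{eq:circle} are then almost equalities. Interpolating its modulus and phase, we can join $u$ to a rotation of $e^{i\theta}$ on $\partial B_{2\sigma_1}$ at cost $\frac\pi2\ln2+o(1)$. By \eqref{eq:gamma} and Lemma~\ref{l:center}, for fixed small $\sigma$,
\[
\int_{B_\sigma(a)}e_\e\ge\frac\pi2\ln\frac\sigma\e+\gamma+\int_{\sigma_1}^\sigma Z+\int_{B_{\sigma_1}(a)}R_3-o(1).
\]
In this disc $\rho\ge1+\ell(d-\sigma)-\frac12\ell^2y_a^2-o(\ell)$. By \eqref{eq:wrong} and $|y_a|\le Y$ we have $\mathcal X_L\ge2\ell y_a^2-o(1)$ for fixed $L$. So the loss $\frac\pi4\tau\ell y_a^2$ due to the weight is at most $\frac12\mathcal X_L+o(1)$. Lower semicontinuity in $\{|y-y_a|<L\}\setminus B_\sigma(a)$ now gives
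\[
\mathcal X\ge\frac\pi2|\ln\e|+\gamma+\WW(P_*)+\frac\pi2\tau d+\frac12\mathcal X_L+\int_{\sigma_1}^\sigma Z+\int_{B_{\sigma_1}(a)}R_3-o(1),
\]
where we let $\ell,\e\to0$ first, and then $\sigma\to0$, $L\to\infty$.

We compare this with \eqref{eq:excess} for $d'=\min(d,\pi/2)$. It follows that equality holds in Propositions~\ref{p:half} and \ref{p:up}, that the three remainders tend to $0$, and that no energy is lost in the weak convergence. In particular $\ell y_a^2\to0$.

\step{Step 3: convergence away from the core.} Consider $P$ in one of three situations:
\begin{itemize}
\item near a point whose distance to $a$ is of order one;
\item near a point of $K$ with $s\to\infty$;
\item rescaled to an annulus $s\sim\sigma$, with $\e\ll\sigma\ll1$.
\end{itemize}
In each case $\e^{-2}\int f\to0$ and the energy density converges in $L^1$. This follows from the absence of energy loss, from $\mathcal X_L\to0$ with Lemma~\ref{l:layer}(a), and from $\int Z\to0$ with \eqref{eq:circle}. Since $|\nabla P|\le C/\e$, we get $\dist(P,\N)\to0$ uniformly. So Lemma~\ref{l:reg} applies on small discs. This gives (iv), and compactness in $C^1$.

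On the annuli, the limit is a $0$-homogeneous harmonic map with $|\partial_\theta n|=\frac12$, hence a rotated copy of $\pp(\theta/2)$. For $|y-y_a|$ large, $P$ is close to $L^+_\alpha$ or to $L^-_\alpha$. By continuity the sign is constant on each side of $y_a$. By \eqref{eq:wrong} it is $\sgn y$ when $|\alpha|$ is of order one. This proves (ii), and selects $P_*=P_d$.

\step{Step 4: the core.} The maps $P(a+\e\,\cdot)$ converge in $C^1_{loc}$ to an entire, hence analytic, solution of $\Delta Q=Df(Q)$. It has a defect at $0$, and $\int f(Q)<\infty$. Since $\int R_3\to0$, the smallest eigenvalue of $Q+\frac13I$ is $0$ everywhere. Moreover its eigenvector is locally constant on the set where the eigenvalues are simple. This set is nonempty, since $Q$ is close to $\N$ at infinity. By analyticity $Q+\frac13I$ annihilates a fixed vector.

Up to a rotation we thus have $Q=\qq(u)$, where $u$ solves the Ginzburg-Landau equation, $\int(1-|u|^2)^2<\infty$, and $u$ has degree one by Step 3. Mironescu's theorem \cite{Mir} says that such a solution is $u_0$, up to a translation and a phase. Since $u(0)=0$, there is no translation. Near $\qq(0)$ the tensors with a double largest eigenvalue form a submanifold of codimension two, and $\qq(u_0)$ meets it transversally, only at $0$. So $a$ is the only defect.

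\step{Step 5: the value of $d$.} Integrate \eqref{eq:poh} with $X=(1,0)$ over $B_\sigma(a)$. As $\int_{B_\sigma(a)}W\le C$ by \eqref{eq:circle}, the limit is $\mathcal F_\sigma(P_d)=-\frac\pi2\tau$. By \eqref{eq:force} this means $b(d)=-\tau/4$.
\end{proof}

The next lemma replaces the ball constructions of \cite{Jerrard,Sandier}. Its proof combines McShane's extension formula with the uncrossing argument used for minimum odd cuts in graphs \cite{PadRao}. We denote by $\mu_1\ge\mu_2\ge\mu_3$ the eigenvalues of $P+\frac13I$, by $n''$ a unit eigenvector for $\mu_3$, and we set $w=\mu_1-\mu_2$.

\begin{lemma}\label{l:center}
Let $P$ be Lipschitz on a closed rectangle $\mathcal R$, with $w>0$ and a noncontractible director on $\partial\mathcal R$. There exist a defect $a$ of $P$ and a Lipschitz map $u\colon\mathcal R\to\mathbb C$ with $|u|=w$, such that $u$ has degree one on every circle about $a$ on which it does not vanish. Moreover $|\partial_vu|^2\le2|\partial_vP|^2$ in every direction $v$, and
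\[
e_\e(P)\ge e_{GL}(u)+R_3,\qquad R_3=\frac{\mu_3^2}{4\e^2}+(\mu_2-\mu_3)^2|\nabla n''|^2.
\]
\end{lemma}

\begin{proof}
Since $f=\frac32\sum\mu_i^2(1-\mu_i)^2$ and $\sum\mu_i=1$, we have
\begin{equation}\label{eq:f}
f=\frac3{16}(1-w^2)^2+\frac32\mu_3^2\Big[(1-\mu_3)^2-\frac14+\frac34w^2+\frac18\mu_3^2\Big].
\end{equation}
The bracket exceeds $\frac16$ because $\mu_3\le\frac13$. Writing $\partial_vP$ in an eigenbasis gives
\[
\tfrac12|\partial_vP|^2\ge\tfrac14|\partial_vw|^2+w^2|\partial_vn|^2+(\mu_2-\mu_3)^2|\partial_vn''|^2.
\]
So we look for $u=we^{2iN}$ with $|\partial_vN|\le|\partial_vn|$.

For a polygonal path $\Gamma$ in $\{w>0\}$, let $\lambda(\Gamma)$ be the length of its image under the director. Loops with $\lambda<\pi$ have contractible image in $\R P^2$. We claim that there is a defect $a$ such that every simple polygon surrounding $a$ has $\lambda\ge\pi$.

If not, the compact set $\{w=0\}$ is covered by the interiors of finitely many simple polygons with $\lambda<\pi$. These cut $\mathcal R$ into cells. Consider the finite families $(A_i)$ of unions of cells which cover $\{w=0\}$ and satisfy $\lambda(\partial A_i)<\pi$. Take one which minimizes $\sum|A_i|$. We have
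\[
\lambda(\partial(A_i\setminus A_l))+\lambda(\partial(A_l\setminus A_i))\le\lambda(\partial A_i)+\lambda(\partial A_l).
\]
So if two sets overlapped, the overlap could be removed from one of them. The $A_i$ therefore have disjoint interiors. Then the class of $\partial\mathcal R$ in $H_1(\R P^2)=\mathbb Z_2$ is the sum of the classes of the $\partial A_i$, which are all zero. This contradiction proves the claim.

Let $\theta$ be the polar angle about $a$. Splitting a closed polygonal path into simple loops shows that $\lambda(\Gamma)\ge\frac12\int_\Gamma d\theta$. In each component of $\{w>0\}$ fix a base point, and let
\[
\psi(x)=\inf\Big\{\lambda(\Gamma)-\frac12\int_\Gamma d\theta:\ \Gamma\text{ joins the base point to }x\Big\}.
\]
This is finite, and $N=\psi+\theta/2$ satisfies $|N(x)-N(x')|\le\lambda([x,x'])$ locally. The map $u=we^{i(\theta+2\psi)}$ has the required properties.
\end{proof}

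Near $\N$ we write $P=\Pi(P)+\nu(P)$, where $\Pi$ is the nearest point projection onto $\N$. Since $Df(P)$ commutes with $P$, it is normal to $\N$ at $\Pi(P)$. Moreover $Df=3\nu+O(|\nu|^2)$. We consider equations of the form
\begin{equation}\label{eq:model}
\mathcal AP:=\Delta P+\mathbf b\cdot\nabla P=\e^{-2}c(x)\,Df(P)+\Phi\qquad\text{in }\omega_2.
\end{equation}
Here $\omega_R$ is the intersection of $B_R$ with a uniformly smooth domain of $\R^2$ or $\R^3$. On the boundary of that domain $P$ is $\N$-valued and bounded in $C^2$. The parameter $\e$ is small, $c$ is positive, and $\mathbf b$, $\Phi$, $c$, $1/c$ are bounded. The following estimate is of the kind proved in \cite{NZ}.

\begin{lemma}\label{l:reg}
There is $\delta_1>0$ with the following property. Let $P$ solve \eqref{eq:model} with $\dist(P,\N)\le\delta_1$. Assume either that the oscillation of $P$ is at most $\delta_1$, or that the dimension is two and $\int|\nabla P|^2\le\delta_1$. Then $\|P\|_{C^{1,1/2}(\omega_{3/2})}\le C$, and
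\[
\e^{-2}\sup_{\omega_1}|\nu|\le C\sup_{\omega_{3/2}}\big(|\nu|+|\nabla P|^2+|\Phi|\big).
\]
\end{lemma}

\begin{proof}
The chain rule gives
\begin{equation}\label{eq:nu}
\mathcal A\,\nu(P)=\e^{-2}c\,Df(P)+D^2\nu(P)(\nabla P,\nabla P)+D\nu(P)\Phi,
\end{equation}
so $\mathcal A|\nu|\ge c\e^{-2}|\nu|-C(|\nabla P|^2+|\Phi|)$. Suppose $|\nabla P|\le2/\sigma$ on a ball of radius $2\sigma\le1$. An exponential barrier then gives $\e^{-2}|\nu|\le C\sigma^{-2}$, hence $|\Delta P|\le C\sigma^{-2}$, on the concentric ball of radius $\sigma$. So $P$, rescaled by $\sigma$, is bounded in $C^{1,1/2}$.

If the maximum of $(2-|x|)|\nabla P|$ were large, we could apply this at a maximum point with $\sigma=1/|\nabla P|$. The rescaled map would have gradient of norm $1$ at the center. Its oscillation and its Dirichlet energy would then be bounded below, which is false for small $\delta_1$. So $\nabla P$ is locally bounded, and the same barrier gives both conclusions.
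\end{proof}

Near the axis and far from the particle we only need information on $P^0$. We set $W^\sharp(p,q)=W(p)-W(q)-DW(q)\cdot(p-q)$.

\begin{lemma}\label{l:out}
There is a box $K_1$ outside which $P^0$ is close to $Q_\infty$ and
\[
W^\sharp(p,P^0)\ge c|p-P^0|^2\qquad\text{for all }|p|\le1.
\]
Moreover $\ell^2\int_\Sigma\rho\sec^2\alpha\,|JP^0|\le C\sqrt\ell$.
\end{lemma}

\begin{proof}
We use a cut-off argument in the spirit of \cite{AF}. Near $Q_\infty$ the function $\Theta=1-n_3^2+|\nu|^2$ satisfies $D^2\Theta\ge c$, $|D\Theta|^2\le C\Theta$ and $D\Theta\cdot DW\ge c\Theta$. The flow $S_\lambda$ of $-D\Theta$ thus decreases $W$ and is $e^{-c\lambda}$-Lipschitz. For small $\delta$ define
\[
\Psi(p)=S_\lambda(p),\qquad\text{where }e^{-c\lambda}=\big(1-c'\ln_+(\Theta(p)/\delta)\big)_+,
\]
and $\Psi=Q_\infty$ outside $\{\Theta<e^{1/c'}\delta\}$. Viewing $\lambda$ as a function of $\Theta$, we have $D\Psi=DS_\lambda\circ(I-\lambda'D\Theta\otimes D\Theta)$ and $e^{-c\lambda}\lambda'|D\Theta|^2\le Cc'$. So $\Psi$ is $1$-Lipschitz if $c'$ is small. It commutes with rotations about $\mathbf e_3$, fixes $\{\Theta\le\delta\}$, and strictly decreases $W$ elsewhere.

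By Proposition~\ref{p:low}(ii), $\Theta(P^0)\le\delta$ on the boundary of the region $\{t>R\}\cup\{|\alpha|>\bar\alpha\}$ of $\Omega$, if $R$ is large and $\bar\alpha$ is close to $\pi/2$. Comparing $P^0$ with $\Psi(P^0)$ gives $\Theta(P^0)\le\delta$ in this region.

The axially symmetric map $Q^0$ with profile $P^0$ solves $\Delta Q^0=\ell^{-2}DW(Q^0)$ in $\Omega$, by symmetric criticality. We apply Lemma~\ref{l:reg} in three-dimensional balls of radius $2\ell$, and interpolate between the $C^0$ and $C^{1,1/2}$ bounds. Outside a slightly larger box $K_1$ this gives $|\nabla Q^0|\le C/\ell$, and shows that $W(P^0)+|DW(P^0)|$ is as small as we wish if $\delta$ is small.

Near $Q_\infty$ choose coordinates made of the director and of the components of $\nu$ in a frame rotating with it. Then $f$ depends only on the latter. In these coordinates $p\mapsto W^\sharp(p,P^0)$ is uniformly convex on a fixed neighborhood of $Q_\infty$, with a critical point at $P^0$. Outside that neighborhood $W(p)\ge c$, while the other terms are small. This proves the first claim.

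Finally, $\Delta\Theta(Q^0)\ge c\ell^{-2}\Theta(Q^0)$ for $t>R$, so $|JP^0|\le Ce^{-ct}$. We also have $|JP^0|\le C\rho/\ell$, by the gradient bound. Thus $|JP^0|\le Ce^{-ct}(\cos\alpha/\ell)^{1/2}$, with a smaller $c$, and we integrate.
\end{proof}

\section{Uniqueness}\label{s:uniq}

\begin{proposition}\label{p:uniq}
Let $j\in\{0,1\}$. For all but finitely many terms of the sequence \eqref{eq:regime}, $P^0$ is the only minimizer of $\E_j$.
\end{proposition}

\begin{proof}
We treat $j=0$ first and $j=1$ second; the two cases differ only in Step 5. Suppose that $P^1\ne P^0$ minimizes $\E_j$, and let $V=P^1-P^0$. Both maps are critical points of $\E_j$. Proposition~\ref{p:low} gives defects $a^0,a^1$, with the same $d$ since $b$ is injective. We set $h=a^1-a^0$, so that $h_1\to0$, and $\sigma_0=d/4$. Since $P^0$ is critical, any competitor $P$ satisfies
\begin{equation}\label{eq:breg}
\E_j(P)-\E_j(P^0)=\int_\Sigma\rho\Big[\frac12|\nabla(P-P^0)|^2+r^2W^\sharp(P,P^0)+(1-j)\frac{\ell^2|J(P-P^0)|^2}{2\cos^2\alpha}\Big].
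\end{equation}
(The axis has zero capacity, and the angular term passes to the limit by Lemma~\ref{l:out}.) We will repeatedly use Lemma~\ref{l:diff} below.

\step{Step 1: decay away from the defects.} Let $\delta(x)$ be the distance from $x$ to the segment $[a^0,a^1]$. We claim that, for some fixed $R$,
\begin{equation}\label{eq:decay}
|V|+|\nabla V|+|e(P^1)-e(P^0)|\le Ce^{-c\delta}\sup_{1\le\delta\le R}|V|\qquad\text{in }K_1\cap\{\delta\ge3\}.
\end{equation}
Let $K_2$ be a strictly larger box, and $\omega=\exp\big(\frac12\min\{\delta,\dist(\cdot,\Sigma\setminus K_2)\}\big)$. Near $K_1$ we have $\omega\ge e^{c\delta}$. Let $\mathcal M$ be the maximum of $\omega|V|$ on $K_2\cap\{\delta\ge1\}$, attained at $\bar x$. It suffices to show that $\delta(\bar x)$ is bounded. Suppose that $\delta(\bar x)\to\infty$.

Assume first that $\dist(\bar x,\Sigma\setminus K_2)\to\infty$. By Proposition~\ref{p:low}(ii), $V/|V(\bar x)|$ converges around $\bar x$ to a nonzero Jacobi field growing at most like $e^{|x|/2}$. It is a field along a minimizing layer in a half-plane, with zero boundary values, or along $Q_\infty$ in the plane. By \eqref{eq:jacobi} its components solve $\Delta\psi=(1-2\sech^2(t+t_0))\psi$ with $t_0\in[0,\infty]$, or $\Delta\psi=r^2\psi$ with a constant $r\ge1$. Testing with $e^{-3|x|/2}\psi$ and using \eqref{eq:coerc} gives $\psi=0$, a contradiction.

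Otherwise $\omega(\bar x)\le C$, so that $\mathcal M^2\le C\int_{\Sigma\setminus K_1}\rho|V|^2$. Near $\Sigma\cap\partial K_1$ we have $|V|\le e^{-c/\ell}\mathcal M$. Compare $P^1$ with the map equal to $P^0$ outside $K_1$ and to $P^1$ inside, interpolated in a unit collar as in Lemma~\ref{l:diff}. By minimality, \eqref{eq:breg} and Lemma~\ref{l:out},
\[
c\int_{\Sigma\setminus K_1}\rho|V|^2\le C\ell^{-1}e^{-2c/\ell}\mathcal M^2.
\]
This is again a contradiction, and \eqref{eq:decay} follows.

\step{Step 2: $h\to0$.} Integrate \eqref{eq:poh} with $X=(0,1)$ over $K_1$, for $P^1$ and for $P^0$. On $\{t=0\}$ we have $P^i_y=\ell\,\pp'(\alpha)$. Subtracting and dividing by $\ell$ gives
\begin{equation}\label{eq:vertical}
\begin{aligned}
&\int_{K_1\cap\{t=0\}}\cos\alpha\;\pp'(\alpha)\cdot V_t\,dy+\int_{K_1}\rho\tan\alpha\,\big(e(P^1)-e(P^0)\big)\\
&\qquad=j\ell\int_{K_1}\rho\sec^2\alpha\;JV\cdot JP^0_y+O\Big(\ell^2\int_{K_1}|V|+e^{-c/\ell}\sup_{1\le\delta\le R}|V|\Big).
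\end{aligned}
\end{equation}
Let $y^i$ be the height of $a^i$. Where $\alpha=o(1)$, Proposition~\ref{p:low} gives $\pp'(\alpha)\cdot P^i_t(0,y)=2\partial_tN_d(0,y-y^i)+o(1)$ uniformly. Also $\partial_tN_d(0,y)\to\pm1$ as $y\to\pm\infty$. With \eqref{eq:decay}, the first term is therefore $-4h_2+o(1+|h_2|)$.

In the second term, the disc $B_{\sigma_0}(a^i)$ contributes $\frac\pi2\ell y^i|\ln\e|+o(1)$ for $P^i$. The rest is $o(1+|h_2|)$, because $\ell y^i\to0$. The right side is $O(\ell(1+|h_2|))$. Hence $(4-\frac\pi2\tau)h_2=o(1+|h_2|)$, and $h\to0$.

\step{Step 3: estimate near the defects.} From now on $s=|x-a^0|$, and discs are centered at $a^0$. Let
\[
\Lambda=|h|+\sup\{|V|:\sigma_0\le s\le R+5\},\qquad\widetilde V=P^1(\cdot+h)-P^0.
\]
Then $\Lambda\to0$, and $\Lambda>0$ by unique continuation. We claim that
\begin{equation}\label{eq:weighted}
|\widetilde V|\le C\Lambda(\e+s)^{-1/2}\qquad\text{in }B_{2\sigma_0}.
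\end{equation}
This holds for $s\ge\sigma_0$. By Proposition~\ref{p:low}(iv), the map $P^1(\cdot+h)$ solves the equation of $P^0$ up to an error $O(\ell|h|(\e+s)^{-2})$. Suppose that the maximum of $(\e+s)^{1/2}|\widetilde V|$ is much larger than $\Lambda$, and is attained at $\bar x$, with $s=\bar s$. The error is then negligible after we rescale by $\e+\bar s$ and divide by $|\widetilde V(\bar x)|$.

If $\bar s$ does not tend to $0$, the limit is a nonzero Jacobi field along $P_d$ which vanishes for $\sigma_0<s<2\sigma_0$. This contradicts analyticity.

If $\bar s\to0$, the two rescaled maps converge as in Proposition~\ref{p:low}(iii). Their limits differ by $O(|x|^{-1/2})$ at infinity, so they coincide. Hence $|\widetilde V(\bar x)|\to0$, and $\widetilde V/|\widetilde V(\bar x)|$ converges to a nonzero solution of the linearized equation, bounded by $C|x|^{-1/2}$. There are two cases.
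\begin{itemize}
\item If $\bar s\gg\e$, its components solve $\Delta\phi=0$ and $\Delta v+v/(4s^2)=0$ in $\R^2\setminus\{0\}$, with $v$ antiperiodic in $\theta$. The Fourier modes have exponents $\pm k$ and $\pm\sqrt{k(k+1)}$, $k\in\mathbb N$, with logarithms when $k=0$. None equals $-\frac12$, so the limit vanishes.
\item If $\bar s=O(\e)$, Lemma~\ref{l:core} shows that the limit is a directional derivative of the vortex. Both $P^0(a^0)$ and $P^1(a^1)$ have a double largest eigenvalue. So the value of the limit at $0$ is tangent to the manifold of such tensors. By transversality the limit vanishes.
\end{itemize}
This proves \eqref{eq:weighted}.

\step{Step 4: the limit of $V/\Lambda$.} By Steps 1 and 3, $h/\Lambda\to h^*$, and $V/\Lambda$ converges in $C^1_{loc}$ away from the defect to an exponentially decaying Jacobi field $V^*$ along $P_d$. We have $(h^*,V^*)\ne(0,0)$, and $\widetilde V/\Lambda\to V^*+h^*\cdot\nabla P_d=O(s^{-1/2})$. We check the two remaining hypotheses of Proposition~\ref{p:jacobi}. For a quantity $A$, let $[\![A]\!](x)$ be its value for $P^1$ at $x+h$ minus its value for $P^0$ at $x$.

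Since $Df(P)$ commutes with $P$, both maps satisfy
\[
\dv(\rho[P,\nabla P])=\rho\,[P,\,r^2DG+\ell^2D_Pk_j].
\]
The difference $[\![\cdot]\!]$ of the right sides is $O(\Lambda/s)$. So the linearized torque on $\partial B_\sigma$ is $O(\sigma)$.

For the force, fix $\sigma\le\sigma_0$. By \eqref{eq:weighted} and rescaled elliptic estimates,
\begin{equation}\label{eq:dens}
|[\![\rho e]\!]|+|[\![\rho r^2W]\!]|\le C\Lambda(\e+s)^{-5/2},\qquad\int_{B_{\sigma_0}}|V||\nabla P^0|\le C\Lambda|\ln\e|.
\end{equation}
The second bound uses $V=\widetilde V(\cdot-h)+P^0(\cdot-h)-P^0$ and the Cauchy-Schwarz inequality. The first bound is too weak to be integrated, but we have
\begin{equation}\label{eq:cancel}
\int_{B_\sigma}[\![\rho e]\!]=O(\Lambda),\qquad\int_{B_\sigma}[\![\rho r^2W]\!]=O(\Lambda).
\end{equation}
To prove the first estimate, insert the translate of one map into the disc of radius $\sigma/2$ about the defect of the other, and interpolate in the surrounding annulus. The interpolation changes the energy by $O(\Lambda)$, and so does the term $k_j$. Translating the weights changes it by $O(\ell|h||\ln\e|)=O(\Lambda)$. The minimality of $P^1$ and of $P^0$ gives the two inequalities.

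For the second estimate we use \eqref{eq:poh} with $X=x-a^i$. Its right side is $-2\rho r^2W-2\ell^2\rho k_j-X\cdot(\mathcal L_t,\mathcal L_y)$. The boundary terms differ by $O(\Lambda)$. So do the integrals of the last two terms, by \eqref{eq:dens} and $|X|=s$.

Now \eqref{eq:dens} and \eqref{eq:cancel} give $\int_{B_\sigma}[\![\mathcal L_t]\!]=O(\ell\Lambda)$. By \eqref{eq:poh} with $X=(1,0)$, the linearized force vanishes. Proposition~\ref{p:jacobi} therefore yields
\[
h_1^*=0,\qquad V^*=-h_2^*\,\partial_yP_d,\qquad h_2^*\ne0.
\]

\step{Step 5: the vertical balance.} We divide \eqref{eq:vertical} by $\Lambda$ and pass to the limit. The first term tends to $-2h_2^*\int\partial_y\partial_tN_d(0,y)\,dy=-4h_2^*$. In the second, the complement of the discs $B_{\sigma_0}(a^i)$ contributes $o(\Lambda)$. By \eqref{eq:dens} and \eqref{eq:cancel}, the discs contribute
\[
(1+o(1))\,\ell h_2\int_{B_{\sigma_0}(a^1)}\rho\,e(P^1)+\tan(\ell y^0)\int_{B_{\sigma_0}}[\![\rho e]\!]+O(\ell\Lambda)=\frac\pi2\tau h_2+o(\Lambda).
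\]
For $j=0$ we obtain $(4-\frac\pi2\tau)h_2^*=0$, a contradiction. So $\E_0$ has a unique minimizer. In particular $P^0$ is invariant under conjugation by $\mathrm{diag}(1,-1,1)$, which means that $\mathbf e_2$ is an eigenvector of $P^0$.

Let now $j=1$. By the last remark, the limits of $P^0$ on the annuli of Proposition~\ref{p:low}(iii) have the form $\pp(\pm\theta/2+c)$. Since $|J\pp'(N)|^2=2$ for all $N$, summing over dyadic annuli gives
\[
\ell\int_{B_{2\sigma_0}}|JP^0_y|^2\longrightarrow\frac\pi2\tau.
\]
We write again $V=\widetilde V(\cdot-h)+P^0(\cdot-h)-P^0$, and use \eqref{eq:weighted}, $h_1=o(\Lambda)$ and the Cauchy-Schwarz inequality. The right side of \eqref{eq:vertical} is then at most $\frac\pi2\tau|h_2|+o(\Lambda)$ in absolute value. Therefore
\[
(4-\pi\tau)|h_2^*|\le0.
\]
Since $\tau<4/\pi$, this is a contradiction.
\end{proof}

\begin{lemma}\label{l:diff}
Let $P^0,P^1$ solve \eqref{eq:model} with the same coefficients and boundary values, and with right sides $\Phi^0,\Phi^1$. Let $V=P^1-P^0$. Assume that $|\nabla P^i|+\e^{-2}|\nu(P^i)|\le C$ and $|\Phi^1-\Phi^0|\le C(|V|+\mu)$ for a constant $\mu$, and set $\Lambda=\|V\|_{L^2(\omega_2)}+\mu$. Then, in $\omega_1$,
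\[
\|V\|_{C^{1,1/2}}+\e^{-2}|\nu(P^1)-\nu(P^0)|\le C\Lambda.
\]
If $\Lambda$ is small and $\chi$ is a cut-off function, there is a map $\widehat P$, equal to $P^i$ where $\chi=i$, such that in $\omega_1$
\[
|e(\widehat P)-e(P^0)|\le C\Lambda,\qquad|\nabla(\widehat P-P^0)|^2+|\widehat P-P^0|^2+|W^\sharp(\widehat P,P^0)|\le C\Lambda^2.
\]
\end{lemma}

In particular, when $\e\to0$ and $\Lambda\to0$, normalized differences converge to tangent fields. In our applications these are Jacobi fields, as one sees by taking the commutator of each equation with $P^i$, which removes $Df$, and subtracting.

\begin{proof}
Let $\zeta=\nu(P^1)-\nu(P^0)$. We can write $Df(p)=B(p)\nu(p)$, with $B$ smooth and $B=3\,\mathrm{Id}$ on $\N$. Thus $Df(P^1)-Df(P^0)=B(P^1)\zeta+O(\e^2|V|)$. Subtracting the two equations \eqref{eq:nu} gives
\[
\mathcal A|\zeta|\ge c\e^{-2}|\zeta|-C(|V|+|\nabla V|+\mu).
\]
By a barrier, $\e^{-2}|\zeta|$ is bounded at any point by $C\sup(\sigma^{-2}|V|+|\nabla V|+\mu)$, where the supremum is over the ball of radius $\sigma$ about that point. The same bound follows for $|\Delta V|$. Elliptic estimates and the usual interpolation and absorption argument give the first claim.

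For the second we take
\[
\widehat P=\Pi\big(\chi\Pi(P^1)+(1-\chi)\Pi(P^0)\big)+\chi\nu(P^1)+(1-\chi)\nu(P^0).
\]
It satisfies $\|\widehat P-P^0\|_{C^1}\le C\Lambda$ and $|\nu(\widehat P)-\nu(P^0)|\le C\e^2\Lambda$. The bounds follow from Taylor's formula in local coordinates in which $f$ depends only on the normal variables, as in the proof of Lemma~\ref{l:out}.
\end{proof}

The last lemma is a nondegeneracy property of the half-degree defect, whose stability is studied in \cite{INSZ}. For our potential it has a short proof.

\begin{lemma}\label{l:core}
A solution of $\Delta V=D^2f(\qq(u_0))V$ in $\R^2$ which tends to $0$ at infinity is a directional derivative of $\qq(u_0)$.
\end{lemma}

\begin{proof}
By \eqref{eq:f} and the symmetry $\mathbf e_2\mapsto-\mathbf e_2$, the system splits into three parts.

The variation of $u$ solves the linearized Ginzburg-Landau equation. Its bounded solutions are spanned by $iu_0$, $\partial_1u_0$ and $\partial_2u_0$ \cite[Chapter~3]{PR}, and decay excludes $iu_0$.

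The component $V_{22}$ solves $\Delta V_{22}=c(x)V_{22}$, with $c>0$ by \eqref{eq:f}. So it vanishes.

Finally, $p=V_{12}+iV_{32}$ solves $\Delta p=\frac32(w_0^2p-u_0\bar p)$. This couples the Fourier coefficients $p_k$ and $p_{1-k}$. For $k\le0$ let $A=|p_k|$ and $B=|p_{1-k}|/w_0$. These are bounded and tend to $0$ at infinity. Kato's inequality and the equation for $w_0$ give
\[
\Delta A\ge\tfrac32w_0^2(A-B),\qquad\dv(w_0^2\nabla B)\ge\tfrac32w_0^2(B-A).
\]
Test these with $(A-c)_+$ and $(B-c)_+$, where $c>0$, and add. We find $A,B\le c$, so $p=0$.
\end{proof}

\section{Proving Theorems~\ref{t:sym} and \ref{t:asympt} and Proposition~\ref{p:sharp}}\label{s:proof}

\begin{proof}[Proof of Theorems~\ref{t:sym} and \ref{t:asympt}]
If Theorem~\ref{t:sym} were false, it would fail along a sequence satisfying \eqref{eq:regime}, with $\tau\le2\beta/\kappa<4/\pi$. So it is enough to argue along such a sequence.

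Let $Q^0$ be the axially symmetric map with profile $P^0$. By Proposition~\ref{p:low} and Lemma~\ref{l:out} we have $|Q^0|^2\ge\frac16-o(1)$, so the cut-off in $G$ does not affect $Q^0$. Let $Q$ be any minimizer of the original energy. It satisfies $|Q|^2\le2/3$, by truncation. The cut-off can only decrease its energy, so \eqref{eq:dual} and Proposition~\ref{p:uniq} give
\[
E(Q)\ge\int_0^{2\pi}\E_1(P_\varphi)\,d\varphi\ge2\pi\,\E_1(P^0)=E(Q^0).
\]
Equality must hold. Hence $P_\varphi=P^0$ for almost every $\varphi$, and $Q=Q^0$.

The problem is invariant under all $R\in O(3)$ with $R\mathbf e_3=\pm\mathbf e_3$, and so is its unique minimizer. The profile $P^0$ has exactly one defect, which lies on $\{y=0\}$ by mirror symmetry. Since $\mathbf e_2$ is an eigenvector of $P^0$, the director is either parallel or orthogonal to $\mathbf e_2$ at every other point. It is orthogonal on the particle, hence everywhere by continuity. The remaining statements are contained in Proposition~\ref{p:low}. The limit $P_d$ does not depend on the subsequence, because $b$ is injective.
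\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:sharp}]
Here $\e\to0$ as $\eta\to0$, and $\liminf\frac\pi2\ell|\ln\e|>2$.

We first construct a dipole. Use the layers $L^+_\alpha$, with their oriented director, outside the cone of aperture $\sigma$ about $-\mathbf e_3$. Inside the cone, linear interpolation gives an $\R^3$-valued extension $v$ of this director and of the anchoring data, with
\[
\int|\nabla v|^2+\ell^{-2}|v-\mathbf e_3|^2\le C\sigma^2|\ln\sigma|/\ell+C_\sigma.
\]
Projecting $v$ onto $\mathbb S^2$ from a suitable point near the origin, as in \cite{HKL}, preserves this bound up to a constant factor. Letting $\sigma\to0$ slowly, we find
\[
\frac\ell{2\pi}\min_{\mathcal H}E\le\int_{-\pi/2}^{\pi/2}2(1-\sin\alpha)\cos\alpha\,d\alpha+o(1)=4+o(1).
\]

Now let $Q$ be mirror symmetric. To bound its energy from below we may cut off $G$, and then assume by density that $Q$ is smooth. Consider any slice $P_\varphi$, with the notation of \S~\ref{s:low}. The lines at heights $y$ and $-y$ are tame together, and then have opposite types. Let $Y$ be the least height of a tame line in $\{y\ge0\}$, or $\pi/(2\ell)$ if there is none. For $|y|<Y$ we have $X(y)\ge4|\sin\alpha|$. Applying \eqref{eq:circle} between the lines $\pm Y$ gives
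\[
\ell\mathcal X\ge\cos(\ell Y)\,\frac\pi2\ell|\ln\e|+4\sin^2(\ell Y)-C\ell\ge\min\Big(4,\frac\pi2\ell|\ln\e|\Big)-C\ell.
\]
Since $\ell\mathcal D\to2$, we obtain $\frac\ell{2\pi}E(Q)\ge4+c$ for small $\eta$, with $c>0$ depending only on $\beta$. So $Q$ is not a minimizer. A minimizer and its mirror image are therefore distinct.
\end{proof}

\end{document}
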